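\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{pr}{Proposition}
\newtheorem{thm}{Theorem}
\newcommand\R{\mathbb R}
\newcommand\cF{\mathcal F}
\newcommand\cY{\mathcal Y}
\newcommand\fg{\mathfrak g}
\newcommand\fh{\mathfrak h}
\newcommand\fa{\mathfrak a}
\newcommand\fl{\mathfrak l}
\newcommand\fs{\mathfrak s}
\newcommand\ft{\mathfrak t}
\newcommand\fc{\mathfrak c}
\newcommand\fsl{\mathfrak{sl}_2(\R)}
\newcommand\Hess{\mathrm{Hess}\,}
\newcommand\pf{\noindent\underline{Proof:} }
\newcommand\qed{\hfill$\Box$\medskip}
\title{Lightlike conformal vector fields on compact Lorentzian manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the Lorentzian Lichnerowicz conjecture for lightlike conformal vector fields, for smooth metrics and in all dimensions. We also construct essential conformal flows which preserve a continuous metric of the conformal class.
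\end{abstract}

\section{Introduction}

Let $(M^n,g)$ be a connected compact Lorentzian manifold without boundary, of class $C^\infty$ and of dimension $n\ge3$. A conformal vector field $X$ is {\em essential} if it is not a Killing field of any smooth metric in the conformal class. It is {\em lightlike} if it has no zeros and $g(X,X)=0$. Lightlike conformal fields arise from the twistor equation: the Dirac current of a twistor spinor is conformal, and in dimension 4 it is lightlike for every half-spinor without zeros (see \cite{BL}). The vertical field of a Fefferman space is of this kind. So is the parallel field of the solvable Lorentzian symmetric spaces, whose twistor spinors were determined by H.~Baum \cite{Baum}.

By a theorem of J.~Ferrand and M.~Obata, the round sphere is the only compact Riemannian manifold with an essential conformal group (\cite{Fer}, \cite{Oba}). The {\em Lorentzian Lichnerowicz conjecture}, which goes back to a question in \cite{DG}, says that a compact Lorentzian manifold with an essential conformal group is conformally flat. In particular, one essential vector field should force flatness (see \cite{DFMPZ}). C.~Frances found many flat examples, and counterexamples in higher signature (\cite{Fr05}, \cite{Fr15}). For analytic metrics the conjecture is known for connected groups in dimension 3 \cite{FM} and for finite $\pi_1(M)$ \cite{MP}. There is also a local analytic version \cite{DFMPZ}, which gives no information on fields without zeros. The results for smooth metrics require a large supply of symmetries (\cite{Pe18}, \cite{Pe23}, \cite{LMZ}). For the dynamics of lightlike Killing fields see \cite{Ze96}, \cite{Ze99}, \cite{MZ}.

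We call $X$ {\em horocyclic} if it is a Killing field of a smooth metric $h$ in the conformal class, and if $h$ has a locally constant sheaf $\fs\simeq\fsl$ of Killing fields with the following properties: $\fs$ commutes with $X$, its orbits are 3-dimensional and Lorentzian, and at each point $X$ is the value of a nilpotent element of $\fs$. On each orbit the flow is then locally the horocycle flow of $SL_2(\R)$. We prove:
\begin{enumerate}
\item
If $X$ is a lightlike conformal field on $(M^n,g)$, then the flow of $X$ is relatively compact in the conformal group, or $X$ is horocyclic, or $(M^n,g)$ is conformally flat. In particular, {\em if $X$ is essential, then $(M^n,g)$ is conformally flat.}
\item
If $(M^n,g)$ is not conformally flat and $\pi_1(M)$ contains no non-abelian free group, then the flow of every lightlike conformal field lies in a compact torus. This applies to all lightlike Dirac currents of twistor spinors.
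\item
In each dimension $n\ge3$ there is a conformally flat $(M^n,g)$ with an essential lightlike conformal field whose flow preserves a {\em continuous} metric of the conformal class.
\end{enumerate}
Fields which have zeros or are not lightlike are not treated, so the full conjecture is not settled here. We know of no earlier example as in 3. It shows that 1 cannot be obtained from bounds on the conformal distortion alone.

The curvature provides an invariant metric of finite volume on an open subset. We show that the shear of the flow grows linearly there (Section 5), construct $\fs$ from the growth rate (Section 6), and extend $\fs$ to $M$ (Section 7). The passage from recurrence to isotropy follows Frances \cite{Fr18}. We also adapt Zassenhaus' commutator argument, the covering argument of \cite{KM}, the Mautner phenomenon, and Dippolito's description of open saturated sets \cite{Dip}. The deformation in Section 8 is modelled on those of \cite{Go85}, \cite{Ghys} and \cite{Bar}.

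\section{Conformal flows and local Killing fields}

Let $\varphi_t$ be the flow of a conformal field $X$. The conformal group is a Lie group acting properly on the bundle of conformal frames of second order. A one-parameter subgroup of a Lie group is relatively compact or properly embedded. In the first case $X$ is a Killing field of an averaged metric. In the second case we have:

\begin{thm}\label{proper} {\em (\cite{Kob}, I.3 and IV.6)}\\
Suppose that the flow is not relatively compact. If $|t_k|\to\infty$ and $z_k\in M$, then the 2-jets of $\varphi_{t_k}$ at $z_k$ leave every compact set of invertible 2-jets.
\end{thm}

Now let $X$ be a Killing field of a semi-Riemannian manifold $(O,h)$ with curvature tensor $R$. Let $j_r$ be the map on the orthonormal frame bundle which records the components of $\nabla^iR$ and $\nabla^iX$ for $i\le r$. The {\em rank} of $z\in O$ is $\max_r\mathrm{rank}\,dj_r(p)$, where $p$ is a frame at $z$. The point $z$ is {\em regular} if the rank is constant near $z$. The regular points form an open dense set, which contains the points of maximal rank.

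\begin{thm}\label{frob} {\em (\cite{Pe16}; see also \cite{Fr18}, Theorem 2.2)}\\
Near a regular point $z$, the Killing fields commuting with $X$ form a locally constant sheaf $\fg$. For large $r$, the fibres of $j_r$ near a frame at $z$ are the local orbits of $\fg$.
\end{thm}

We also use {\em Killing transport}: along any curve, the 1-jet of a Killing field and the 2-jet of a conformal field satisfy a linear differential equation with smooth coefficients.

\section{General properties of lightlike conformal fields}

In Sections 3--7, $X$ is a lightlike conformal field whose flow is {\em not relatively compact}. The word invariant refers to this flow, and $C$ denotes various constants.

Choose a lightlike field $N$ with $g(X,N)=1$, and put $\theta=g(X,\cdot)$, $\alpha=g(N,\cdot)$. We identify $H=X^\perp/\R X$ with $\{X,N\}^\perp$ and with $H^*$. A vector $y\in H_z$ defines the {\em null rotation}
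\[
U_y:\quad X\mapsto X,\qquad e\mapsto e-\langle y,e\rangle X\quad(e\in H_z),\qquad N\mapsto N+y-\tfrac12|y|^2X .
\]
Write $\varphi_t^*g=\lambda_t^2g$. Then $d\varphi_tX=X$ and
\begin{equation}\label{dphi}
d\varphi_te=\lambda_tS_te-b_t(e)X,\qquad d\varphi_tN=\lambda_t^2N+\lambda_tS_tb_t-\tfrac12|b_t|^2X .
\end{equation}
Here the {\em rotation} $S_t$ is an isometry between fibres of $H$, and the {\em shear} is
\[
b_t=(\alpha-\varphi_t^*\alpha)|_H=\int_0^t\varphi_s^*\beta\,ds,\qquad \beta:=-(L_X\alpha)|_H .
\]
The 2-jet of $\varphi_t$ is determined by $\lambda_t,S_t,b_t$ and $d\lambda_t$. The {\em twist} $J$ is the skew endomorphism of $H$ given by $d\theta$. It depends only on the conformal class, so $|J|^2$ is an invariant function.

A {\em bounded invariant metric} is a smooth invariant metric $h=\rho^2g$ on a non-empty open invariant set $O$, with $\rho>0$ bounded. It has finite volume, so almost every point of $O$ is recurrent. We call it {\em tame} if $\rho$, extended by $0$, is continuous on $M$.

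\begin{pr}\label{iso}
Let $(O,h)$ be a bounded invariant metric and $\mathcal T$ a finite family of smooth invariant tensor fields on $O$. Suppose $\varphi_{t_k}z\to z\in O$ with $|t_k|\to\infty$. Then $b_{t_k}(z)$ tends to infinity and stays at bounded distance from the subspace $\{y\in H_z\mid U_y\mathcal T_z=\mathcal T_z\}$. Moreover, $J=0$ on $O$.
\end{pr}

\pf The $\varphi_{t_k}$ are isometries of $h$. Hence $\lambda_{t_k}(z)\to1$, and their 2-jets are controlled by their 1-jets. Theorem \ref{proper} gives $b_{t_k}(z)\to\infty$. By (\ref{dphi}) the tensors $U_{b_{t_k}}\mathcal T_z$ are bounded. The stabilizer of $\mathcal T_z$ is an algebraic subgroup of $H_z$, hence a subspace. Orbits of unipotent linear groups are closed, so the quotient of $H_z$ by this subspace embeds properly. This proves the first claim.

At a recurrent point, $\mathrm{Ric}^h$ is therefore fixed by $U_{sy}$, $s\in\R$, for some $y\ne0$. The coefficient of $s^4$ in $\mathrm{Ric}^h(U_{sy}N,U_{sy}N)$ shows that $\mathrm{Ric}^h(X,X)=0$. By Bochner's formula for a lightlike Killing field, $\mathrm{Ric}^h(X,X)$ is a positive multiple of $|J|^2$. \qed

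\begin{pr}\label{twist}
If there is a bounded invariant metric, then $J\equiv0$ on $M$. If $(M,g)$ is not conformally flat, then there is a tame invariant metric.
\end{pr}

\pf For a smooth invariant function $k$, the norm $\rho$ of $dk|_H$ satisfies $\rho=\lambda_t\cdot\rho\circ\varphi_t$. It defines a tame invariant metric unless $\rho\equiv0$. For $k=|J|^2$, Proposition \ref{iso} gives $k=0$ on the open set $\{\rho>0\}$, so this set is empty. Since $X^\perp$ is bracket generating where $J\neq0$, the function $|J|$ is constant. This proves the first claim. It also shows that every smooth invariant function is constant if $J\ne0$.

Give $X$, $H$ and $N$ the weights $0$, $1$ and $2$. Let $n\ge4$, and let $j$ be the least total weight for which the corresponding part $W_j$ of the $(4,0)$-Weyl tensor is not identically zero. Then $j\ge2$, and (\ref{dphi}) gives
\[
|W_j|=\lambda_t^{\,j-2}\cdot|W_j|\circ\varphi_t .
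\]
If $j\ge3$, take $\rho=|W_j|^{1/(j-2)}$. For $n=3$ the same construction applies to the Cotton tensor, with exponent $j\ge1$ in place of $j-2$.

It remains to exclude $j=2$. The components of $W_2$ are $W(X,e,X,e')$. If $J\equiv0$, then $X$ is locally parallel for a metric of the class (see Section 4), and $W_2=0$. So $J\neq0$, and $|W_2|$ is a positive constant. For lightlike $\xi$ let $Q(\xi)$ be the norm of the endomorphism $W(\cdot,\xi)\xi$ of $\xi^\perp/\R\xi$. The function $Q$ is continuous, conformally invariant and homogeneous of degree 2, and $Q(X)=|W_2|$. From $Q(d\varphi_tN)=Q(N)$ and (\ref{dphi}) we get $|b_t|\le C$ wherever $\lambda_t\le1$. Evaluate
\[
\varphi_t^*d\theta=\lambda_t^2\,(d\theta+2\,d\log\lambda_t\wedge\theta)
\]
on $(\xi,N)$ with $\xi\in X^\perp$, and use that $d\theta(X,\cdot)$ is a multiple of $\theta$. It follows that $d\log\lambda_t$ is uniformly bounded on $X^\perp$ wherever $\lambda_t\le1$. By Chow's theorem, any two points are joined by a curve of bounded length tangent to $X^\perp$. The mean value of $\lambda_t^n$ is $1$, so $C^{-1}\le\min\lambda_t\le1$. At a minimum point $d\lambda_t=0$, and the 2-jet of $\varphi_t$ is bounded there. This contradicts Theorem \ref{proper}. \qed

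\section{Conformal fields without twist}

Until the end of Section 7 we assume that there is a tame invariant metric. Then $X^\perp$ is tangent to a foliation $\cF$. If $u$ is a local defining function of $\cF$, then $X$ is the gradient of $\pm u$ for a metric of the class. It is Killing, hence parallel, for this metric. So we have Rosen coordinates (see \cite{MZ}, Section 2). By a {\em chart} we mean an embedded transversal $D=I\times P$ to $X$, with $I$ an interval and $P\subset\R^{n-2}$ a ball, such that
\[
\pi:D\times\R\to M,\qquad \pi(u,x,v)=\varphi_v(u,x),
\]
pulls the conformal class back to that of $g_D=2\,du\,dv+g_u$. Here $X=\partial_v$, and $g_u$ is a Riemannian metric on the {\em plaque} $\{u\}\times P$. Charts are assumed to extend beyond their closures. In a chart, $\nabla$, $\mathrm{Hess}$ and norms refer to $g_u$, and a dot denotes $\partial_u$.

If $z\in D$ and $z'=\varphi_tz\in D'$, then points near $z$ reach $D'$ at a time $T$ with $T(z)=t$. The germ
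\[
\gamma(u,x,v)=(F(u),\psi_u(x),v-T(u,x))
\]
satisfies $\pi'\circ\gamma=\pi$. We call it a {\em return}, and we put $c(\gamma)=F''/2F'$. Since $\gamma$ is conformal,
\begin{equation}\label{ret}
\psi_u^*g_{F(u)}=F'g_u,\qquad \dot\psi_u=d\psi_u(\nabla T),\qquad \Hess T=c(\gamma)g_u+\tfrac12(\dot g_u-\psi_u^*\dot g_{F(u)}).
\end{equation}
The third equation is the $u$-derivative of the first. Changes of charts are homotheties on plaques, so $\nabla$ does not depend on the chart. The factor $\lambda_T$ is comparable with $\sqrt{F'}$, and $b_T=dT|_H+O(1)$ if $F'$ is bounded.

Put $m=\inf_t\lambda_t\le1$ and $M_+=\{m>0\}$. Then $m=\lambda_t\cdot m\circ\varphi_t$, so $\mu=m^n\mathrm{vol}_g$ is a finite invariant measure. The domain of every bounded invariant metric lies in $M_+$.

\begin{pr}\label{drift}
$M_+$ is a union of leaves of $\cF$. The drift $\bar b=\lim_{|t|\to\infty}b_t/t$ exists almost everywhere on $M_+$ and is an invariant section of $H^*$. On almost every plaque in $M_+$ there are a function $f>0$ and a constant $c$ with
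\[
\Hess f=c\,g_u,\qquad \bar b=df/f\quad\mbox{almost everywhere.}
\]
For almost every $z\in M_+\cap D$, and all returns $\gamma_k$ at $z$ with $|t_k|\to\infty$, $z'_k\to z$ and $F_k'\to1$, we have $T_k/t_k\to f/f(z)$ near $z$ in its plaque and $c(\gamma_k)/t_k\to c/f(z)$.
\end{pr}

\pf Fix finitely many charts whose middle halves meet every orbit within bounded time. Consider a return between such halves with $F'$ bounded. Along a radial segment in the plaque of $z$, the map $\psi_u$ is a homothety of bounded ratio. Also $\Hess T$ is bounded along it, because $c(\gamma)$ is constant on the plaque. So $\psi_u$ and $T$ have limits at the end of the segment, and the return continues as long as $\psi_u$ stays in $D'$. It is therefore defined on a ball of uniform radius $\varepsilon_0$ in the plaque. On this ball $m\le Cm(z)$, which proves the first claim.

The flow acts on the unit sphere bundle of $(H,m^2g)$ over $M_+$ and preserves a finite measure. The function $\beta$ on this bundle is bounded by $C/m$, hence integrable. Birkhoff's theorem gives $\bar b$, and shows that $|\bar b|/m$ is at most the time average of $C/m$. By Jensen's inequality,
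\begin{equation}\label{Ln}
\int_{M_+}|\bar b|^n\,\mathrm{vol}_g\le C\int_{M_+} m^{-n}d\mu<\infty .
\end{equation}
Returns as in the statement exist at almost every $z$, by Poincar\'e recurrence. By (\ref{ret}), a subsequence of $T_k/\max(|t_k|,|c(\gamma_k)|)$ converges in $C^2$ on the $\varepsilon_0$-ball. The limit $f\not\equiv0$ satisfies $\Hess f=c\,g_u$. At points where $f\ne0$ and $\bar b$ exists, $\bar b=\lim dT_k/T_k=df/f$. A zero of $f$ would be a regular point or a non-degenerate critical point, and $df/f$ would not be in $L^n$ near it. By (\ref{Ln}) and Fubini's theorem, $f$ has no zeros for almost every plaque. These local functions are determined by $\bar b$ up to constant factors, so they can be glued over the plaque. Since $f(z)\neq0$, the last claim follows. \qed

Now let $(O,h)$ be any bounded invariant metric. In a chart consisting of regular points write $h=\sigma^2g_D$. The elements of the algebra $\fg$ of Theorem \ref{frob} are conformal for $g_D$ and commute with $\partial_v$. So they have the form
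\begin{equation}\label{kill}
A=\tau(u)\partial_u+Z(u,x)+\chi(x)\partial_v,\qquad L_Zg_u+\tau\dot g_u=\tau'g_u,\qquad \dot Z=-\nabla\chi .
\end{equation}
Let $\ft$ be the image and $\fa$ the kernel of $A\mapsto\tau\partial_u$. Put
\[
\fg_u=\{A\mid\tau(u)=0\},\qquad \fh_u=\{A\in\fg_u\mid Z(u,\cdot)=0\}.
\]
A Killing field vanishing on a hypersurface is zero. Hence $A\in\fh_u$ is determined by $\chi$, and
\begin{equation}\label{filt}
[\fg,\fh_u]\subset\fg_u,\qquad[\fg_u,\fg_u]\subset\fg_u,\qquad[\fg_u,\fh_u]\subset\fh_u,\qquad[\fh_u,\fh_u]=0 .
\end{equation}
For $A\in\fh_u$ we have $\tau'(u)=0$. Differentiating (\ref{kill}) and $2A(\log\sigma)+\tau'=0$ in $u$, we obtain on the plaque
\begin{equation}\label{hu}
\Hess\chi=-\tfrac12\tau''(u)\,g_u,\qquad d\log\sigma(\nabla\chi)=\tfrac12\tau''(u).
\end{equation}
By Theorem \ref{frob}, $\cY_z=\{\nabla\chi(z)\mid A\in\fh_u\}$ is the space of those $y$ for which $U_y$ fixes all $\nabla^iR$ and $\nabla^iX$ at $z$.

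We call a regular point {\em generic} if $\dim\cY_z$ and $\dim\fg_u$ are constant near it. Generic points are dense. Near such a point $\ft$ is zero or transitive. By Lie's classification we can then choose $u$ so that all $\tau$ are polynomials of degree at most 2. In particular, $\ft\subset\fsl$.

Among the points of maximal rank take those with minimal $\dim\cY_z$, and among these the points with minimal $\dim\fg_u$. They form a non-empty open invariant set $O_1$ of generic points. Whether a point of $O$ lies in $O_1$ depends only on the values of the $j_r$ at that point.

\begin{pr}\label{split}
Let $z=(u,x)$ be regular. Let $\gamma$ be a return from $z$ to $z'$ in the same chart. If $z'$ is close to $z$ and the rotation is close to the identity, then $\gamma=\exp A_1\circ\exp A_2$ with $A_1\in\fg$ close to $0$ and $A_2\in\fh_u$.
\end{pr}

\pf Let $p$ be a frame at $(z,0)$. After a translation in $v$, the image of $p$ under $\gamma$ is $p'U_b$ with $p'$ close to $p$. Hence $j_r(pU_{-b})=j_r(p')$ is close to $j_r(p)$. As in Proposition \ref{iso}, $b=b_0+y$ with $b_0$ small and $y\in\cY_z$. By Theorem \ref{frob}, $p'U_{b_0}=(\exp A_1)p$ with $A_1$ small. The null rotation $U_y$ and the translation are induced by an element $A_2\in\fh_u$. Local isometries with the same 1-jet coincide. \qed

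\section{Non-vanishing of the drift}

We fix a tame invariant metric $(O,h)$ and its set $O_1$.

\begin{pr}\label{nonzero}
$\bar b\ne0$ almost everywhere on $O_1$.
\end{pr}

\pf We work in a small chart $D\subset O_1$ in which the $\tau$ are polynomials of degree at most 2. All constants are uniform in $z=(u,x)$, which ranges over a smaller box, and in a large parameter $L$. Define seminorms on $\fg$ by
\[
|A|_z=|\tau(u)|+|Z(z)|+|\nabla Z(z)|,\qquad
\|A\|_{z,L}=L|\tau(u)|+|Z(z)|+|\nabla Z(z)|+L^{-1}|d\chi(x)| .
\]
Their kernels are $\fh_u$ and $\R X$. The second gives the weights $L,1,L^{-1}$ to the quotients of the filtration $\fg\supset\fg_u\supset\fh_u\supset\R X$. So (\ref{filt}) yields
\begin{equation}\label{br}
\|[A,A']\|_{z,L}\le C\|A\|_{z,L}\|A'\|_{z,L}.
\end{equation}
Call $A$ {\em small} if $\|A\|_{z,L}$ is below a suitable constant. Since $X$ is central, the Campbell--Hausdorff product of small elements converges in $\fg$. Their group commutator satisfies (\ref{br}) as well, and it vanishes only if their bracket does. On the slab $|u'-u|<1/L$, $|x'-x|<\varepsilon_0$, Taylor's formula gives $L|\tau|+|Z|\le C\|A\|_{z,L}$. Hence the small elements act there as a local group.

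We call a small $A$ a {\em loop at $z$} if $\pi\circ\exp A=\pi$ near $(z,0)$, that is, if $\exp A$ is a return. Both sides are local isometries, so the identity spreads over the slab. Thus inverses and small products of loops are loops. Likewise, a loop remains a loop along any path in $D$ on which it stays small.

Let $A\in\fa$ be a loop. By (\ref{hu}), $\Hess\chi$ vanishes for elements of $\fa\cap\fh_u$. So $Z(u,\cdot)$ and $\Hess\chi$ are $O(|A|_z)$, and at $z$
\begin{equation}\label{Tchi}
|T+\chi|+|dT|_H+d\chi|\le C|A|_z\,(1+|d\chi|).
\end{equation}

Almost no $z$ is periodic. Otherwise one of the countably many returns would fix a set of positive measure in $D$. At a density point, some $\varphi_t$ with $t\ne0$ would have the 1-jet of the identity. It would be the identity nearby, against Theorem \ref{proper}.

Let $z$ be non-periodic, and let $A_j\ne0$ be loops at $z$ with $|A_j|_z\to0$. Assume that $A_j\in\fa$ for all $j$, or that $A_j\to0$ modulo $X$. We claim that $|T_j(z)|\to\infty$. Otherwise $T_j(z)\to0$ along a subsequence. Since $\pi$ is locally injective, $\exp A_j$ is then the identity. In both cases $A_j\to0$ in $\fg$, in the first by (\ref{Tchi}). This forces $A_j=0$ and proves the claim.

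By Theorem \ref{proper}, non-zero loops therefore cannot tend to $0$ modulo $X$. Together with (\ref{br}) this shows:
\begin{equation}\label{nil}
\mbox{sufficiently long iterated commutators of small loops at $z$ vanish.}
\end{equation}

{\bf Step 1.} {\em Let $z$ be non-periodic with $\bar b(z)=0$. Then there is no sequence of non-zero loops $A_j\in\fa$ at $z$ with $|A_j|_z\to0$.}

Suppose there is one. Let $\fl\subset\fa$ be a subalgebra of least dimension containing such a sequence. Then finitely many terms of any tail generate $\fl$. For large $L$ their seminorms $\|\cdot\|_{z,L}$ are close to $|\cdot|_z$. By (\ref{nil}) there is a last non-zero iterated commutator of these terms, and it is central in $\fl$. Taking later and later tails, we find a sequence of the same kind in the centre of $\fl$. So $\fl$ is abelian.

Since $|T_j(z)|\to\infty$ and $b_t(z)=o(t)$, formula (\ref{Tchi}) gives $A_j/T_j(z)\to-X$. Hence $X\in\fl$. Write $X=\sum a_iE_i$, where the $E_i$ are a basis of $\fl$ taken from a late tail. Put
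\[
E(s)=\sum\lfloor sa_i\rfloor E_i,\qquad s\ge0 .
\]
Then $E(s)-sX$ is bounded, and $|E(s)|_z\le\sum|E_i|_z$. So all $E(s)$ are small for one large $L$. They arise from each other by adding terms $\pm E_i$, hence they are all loops. Their return times tend to infinity while their 2-jets stay bounded. This contradicts Theorem \ref{proper}.

\medskip
{\bf Step 2.} {\em Commuting loops.}

Suppose that $\bar b=0$ on a set of positive measure. By Step 1 and Egorov's theorem, there are $\eta_0>0$ and a set $G\subset D$ of positive measure with the following properties. The points of $G$ are non-periodic, $b_t/t\to0$ uniformly on $G$, and no $z\in G$ has a non-zero loop $A\in\fa$ with $|A|_z\le\eta_0$.

Let $A,A'$ be sufficiently small loops at $z\in G$. By (\ref{nil}), the iterated commutators of their images in $\ft$ eventually vanish. So these images are zero or commute with a non-zero element. Centralizers of non-zero elements of $\fsl$ are lines, hence the images commute. The group commutator of $A$ and $A'$ is therefore a loop in $\fa$, and it is zero by the choice of $G$. Thus $[A,A']=0$. For two such loops, with components $(\tau_1,Z_1,\chi_1)$ and $(\tau_2,Z_2,\chi_2)$, this gives
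\begin{equation}\label{comm}
\tau_1,\tau_2\ \mbox{ are linearly dependent},\qquad d\chi_1(Z_2)=d\chi_2(Z_1).
\end{equation}

\medskip
{\bf Step 3.} {\em For each $\eta>0$ there are $L$ and a subset $G'\subset G$ of at least half the measure such that every $z\in G'$ has a loop $A_z$ with $\|A_z\|_{z,L}\le\eta$ and $|d\chi(x)|\ge1$.}

The flow preserves a finite measure on the orthonormal frame bundle of $(H,h)$ over $O$. Let $\eta'$ be small and $K,\Theta$ be large. Cut the part of this bundle over $D$ into at most $C(\eta')\Theta/K$ cells of diameter at most $\eta'$ and of $u$-width at most $K/\Theta$. The points of a cell which do not return to it within time $\Theta$ have disjoint orbit segments of length $\Theta$. So their transversal measure is at most $C/\Theta$. Summing over all cells gives at most $C(\eta')/K$.

Let $\eta_1$ be much smaller than $\eta$. Choose $\eta'$ so small that Proposition \ref{split} gives $A_1$ of norm at most $\eta_1$ at most points of $G$. Then choose $K$ large. Most $z\in G$ now have a return $\exp A_1\circ\exp A_2$ with $0<t\le\Theta$ and $|u'-u|\le K/\Theta$. Put $L=\eta_1\Theta/K$. Then $\|A_1\|_{z,L}\le C\eta_1$. Moreover, $\|A_2\|_{z,L}\to0$ as $\Theta\to\infty$, because $b_t=o(\Theta)$. The product is the loop $A_z$. For small $\eta'$ the time $t$ is large at most points of $G$, and then $|d\chi(x)|\ge1$ by Theorem \ref{proper}.

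\medskip
{\bf Step 4.} {\em A covering argument.}

Fix a small $\varepsilon>0$, and let $\eta$ be much smaller. Some line $I\times\{x\}$ meets $G'$ in a set whose measure is bounded below independently of $\eta$. For $z=(u,x)$ in this set, let $r(z)$ be the largest $r$ such that the components of $A_z$ satisfy
\[
r\,|d\chi(x)|\le\varepsilon\qquad\mbox{and}\qquad L|\tau|\le\varepsilon\ \mbox{ on }[u-r,u+r].
\]
At all points of this interval, $A_z$ is a loop of seminorm at most $C\varepsilon$. We divide the points into finitely many classes. Those with $r|d\chi(x)|=\varepsilon$ are grouped by the direction of $d\chi(x)$, so that angles within a class are less than $\pi/4$. The remaining points form one class.

Let $z_1,z_2$ lie in one class, with $|u_1-u_2|\le r_1$ and $r_2\le2r_1$. For small $\varepsilon$, Step 2 applies at $z_2$. In a class of the first kind, $\dot Z_1=-\nabla\chi_1$ gives at $z_2$
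\[
|d\chi_2(Z_1)|\ge C^{-1}|u_1-u_2|\,|d\chi_1|\,|d\chi_2|-C\eta|d\chi_2|,\qquad |d\chi_1(Z_2)|\le C\eta|d\chi_1| .
\]
By (\ref{comm}), $|u_1-u_2|\le C(\eta/\varepsilon)r_1$. In the last class, $\tau_2$ is a non-zero multiple of $\tau_1$. Therefore
\[
|\tau_1(u_2)|\le(\eta/\varepsilon)\max\{|\tau_1(u)|\;:\;|u-u_1|\le3r_1\},
\]
and $\tau_1$ is a non-zero polynomial of degree at most 2. In both cases, for given $z_1$ the possible $u_2$ form a set of measure at most $C\sqrt{\eta/\varepsilon}\;r_1$.

Apply Vitali's lemma in each class to the intervals of radius $r(z)/3$. It yields disjoint intervals such that every point of the class plays the role of $z_2$ for one of their centres $z_1$. So the line meets $G'$ in a set of measure at most $C\sqrt{\eta/\varepsilon}$. For small $\eta$ this is a contradiction. \qed

\section{The radial field and the local action of $SL_2(\R)$}

\begin{pr}\label{maut}
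On almost every plaque in $O_1$ we have $\nabla f\in\cY$, $c>0$ and $|\nabla f|^2=2cf$.
\end{pr}

\pf The function $\kappa=|\bar b|_h=|\nabla f|/(f\sigma)$ is invariant. By the theorems of Lusin, Lebesgue and Egorov, there is a compact set $I_0\subset I$ of almost full measure with the following property. The map $u\mapsto\arctan\kappa(u,\cdot)\in L^1(P)$ is continuous on $I_0$, and the points of $I_0$ are uniformly Lebesgue points of it. Almost every $z=(u,x)\in I_0\times P$ has returns $\gamma_k$ with $t_k\to\infty$ to points $(u_k,x_k)\to z$, with $u_k\in I_0$ and with rotations tending to the identity. Normalize $f(z)=1$.

By Proposition \ref{split}, $\gamma_k=\exp A_{1,k}\circ\exp A_{2,k}$ with $A_{1,k}\to0$ and $A_{2,k}\in\fh_u$. By Proposition \ref{drift}, $-A_{2,k}/t_k$ converges to an element of $\fh_u$ with $\chi=f$. Hence $\nabla f\in\cY$, and (\ref{hu}) gives
\begin{equation}\label{sig}
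d\log\sigma(\nabla f)=-c .
\end{equation}
Use the coordinate $s=t_k(u'-u)$ in the source and $t_k(u'-u_k)$ in the target. Modulo $X$, the maps $\exp A_{1,k}$ then tend to the identity, and
\[
A_{2,k}\longrightarrow c\,s^2\partial_s+s\nabla f .
\]
In both coordinates, $\arctan\kappa$ tends locally in $L^1$ to $\arctan\kappa(u,\cdot)$, which does not depend on $s$. So $\kappa(u,\cdot)$ is preserved by the time-one map of the limit field, for small $s$. This means $d\kappa(\nabla f)=0$ at $z$. Since $\nabla f(z)\ne0$ by Proposition \ref{nonzero}, formula (\ref{sig}) yields
\[
0=d\log\kappa(\nabla f)=c-|\nabla f|^2/f+c .
\]
This holds at almost every point, hence on almost every plaque. \qed

Thus $V=\nabla f/c$ is an invariant measurable section of $H$ over $O_1$. It satisfies
\begin{equation}\label{V}
\nabla V=\mathrm{Id},\qquad \bar b=2\langle V,\cdot\rangle/|V|^2 .
\end{equation}
We call $V$ the {\em radial field}. So far it is smooth only along plaques.

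\begin{pr}\label{smooth}
On a non-empty open subset of $O_1$, $V$ agrees almost everywhere with a smooth section.
\end{pr}

\pf Let $O_2\subset O_1$ be the open invariant set where $d\sigma$ does not vanish on $\cY$. By (\ref{sig}) it has full measure in $O_1$. It is again defined by a condition on the $j_r$, because $\nabla^hX$ determines $d\log\sigma|_H$. Let $\cY^0$ be the kernel of $d\sigma$ in $\cY$, of rank $k$. By (\ref{hu}), it is spanned along plaques by parallel fields. If $k=0$, then $V$ is the unique element of $\cY$ with $d\log\sigma(V)=-1$, and we are done.

Suppose $k>0$. Let $V^0$ be the orthogonal projection of $V$ to $\cY^0$. Put $p=|V^0|_h^2$ and $\Xi=(1+p)^{-1/2}V^0$, regarded as a vector field orthogonal to $X$ and $N$. It is smooth along almost every leaf, and $\nabla V^0$ is the projection onto $\cY^0$. In a chart, $\Xi=\Xi'-\alpha(\Xi')\partial_v$ with $\Xi'$ tangent to the plaques and independent of $v$. Therefore
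\[
\mathrm{div}_h\Xi=d+\beta(\Xi),\qquad d=(1+p)^{-1/2}\Big(k-\frac p{1+p}\Big)\in(0,k].
\]
We have $|\Xi|_g\le1/\rho$. Since $d\sigma(\Xi)=0$, this implies $|d\rho(\Xi)|\le C$. Let $\zeta$ be a smooth function with $\zeta=0$ on $[0,1]$ and $\zeta=1$ on $[2,\infty)$. Then $\Xi_\varepsilon=\zeta(\rho/\varepsilon)\,\Xi$ is bounded and has bounded divergence.

We claim that $\Xi_\varepsilon$ is complete in $O_2$. By tameness, an integral curve defined on a finite interval has a limit in $O$. Modulo $X$, the curve follows a parallel section of $\cY^0$. As $c\neq0$, the algebra $\ft$ is transitive. By (\ref{kill}), brackets of $\fh_u$ with an element outside $\fg_u$ produce $A\in\fg_u$ for which $Z(u,\cdot)$ is this parallel section. Continue $A$ along the curve. Its $h$-length is constant, and its 1-jet is bounded by Killing transport. The velocity of the curve is $a_1A+a_2X$ with bounded coefficients. Transport a frame by this time-dependent Killing field. The frame converges, and all $j_r$ are constant on it. So the limit point lies in $O_2$, which proves the claim.

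The flow of $\Xi_\varepsilon$ preserves the set $O_2$, which has finite volume. By Fubini's theorem its Jacobian is given by the divergence as usual. Hence $\int\mathrm{div}_h\Xi_\varepsilon\,\mathrm{vol}_h=0$. The derivative of the cut-off contributes $O(\varepsilon^{n-1})$, and $|\beta(\Xi)|\le C/\rho$ is integrable. Let $\varepsilon\to0$. Since $\Xi$ is an invariant section of $H$, Birkhoff's theorem gives
\[
0=\int_{O_2}(d+\beta(\Xi))\,\mathrm{vol}_h=\int_{O_2}(d+\bar b(\Xi))\,\mathrm{vol}_h .
\]
This is impossible, because $d>0$ and $\bar b(\Xi)\ge0$ by (\ref{V}). \qed

Let $\Omega$ be the largest open subset of $M$, contained in $M_+$, which carries a smooth section $V$ of $H$ without zeros satisfying (\ref{V}) almost everywhere. It is invariant and non-empty.

\begin{pr}\label{sat}
$\Omega$ is a union of leaves of $\cF$, and $|V|_g$ is bounded below on $\Omega$ by a positive constant.
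\end{pr}

\pf Let $(u_0,x_0)\in\Omega$ in some chart. For $u$ near $u_0$ the plaques lie in $M_+$. For almost every such $u$, normalize the function of Proposition \ref{drift} so that $f=\frac12|V|^2$ near $x_0$. Along the segments issuing from $x_0$, the equation $\Hess f=g_u$ is a linear differential equation for $(f,df)$. Its coefficients and initial values are smooth in $u$. So $f$ extends smoothly to all plaques near $\{u_0\}\times P$, with $\Hess f=g_u$ and $|\nabla f|^2=2f$.

A zero of $f$ would be a non-degenerate critical point on its plaque. It would persist on all nearby plaques, and $f$ would vanish there too. This contradicts Proposition \ref{drift}. Hence $V=\nabla f$ extends over the plaque, and $\Omega$ is a union of leaves. Finally, the geodesic of $g_u$ in the direction $-V$ would reach a zero of $V$ at distance $|V|$. So $|V|$ is at least the uniform size of the plaques. \qed

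From now on $h=g/|V|_g^2$. This is a bounded invariant metric on $\Omega$, and $\sigma=1/|V|$ in every chart. By Proposition \ref{iso}, formula (\ref{V}) and continuity,
\begin{equation}\label{fix}
\mbox{the null rotations $U_{sV}$ fix every smooth invariant tensor field on $\Omega$.}
\end{equation}

\begin{pr}\label{sl2}
On $\Omega$ there is a locally constant sheaf $\fs\simeq\fsl$ of Killing fields of $h$ which commute with $X$. Its orbits are 3-dimensional, tangent to $X$ and $V$, and transversal to $\cF$. The fields $\tau\partial_u$ define a transversal projective structure of $\cF$ on $\Omega$. The element with $\tau(u)=\tau'(u)=0$, $\tau''(u)=2$ equals $-\frac12|V|^2X$ on the plaque $\{u\}\times P$.
\end{pr}

\pf First consider a generic point of $h$. By (\ref{fix}), $V\in\cY$. A parallel field annihilating $\sigma$ is orthogonal to $V$, hence zero because $\nabla V=\mathrm{Id}$. By (\ref{hu}), $\fh_u/\R X$ is therefore a line, spanned by an element with $\tau''(u)\neq0$. Since $\ft$ is transitive, $\ft=\fsl$.

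We now calculate modulo $X$. We have $[\fa,\fh_u]\subset\fa\cap\fh_u=0$. So the centralizer $\fc$ of $\fa$ is an ideal containing $\fh_u$. It maps onto $\ft$ with central kernel, hence $[\fc,\fc]\simeq\fsl$. Bracketing $\fh_u$ with an element of $\fc\cap\fg_u$ with $\tau'(u)\ne0$ shows that $\fh_u\subset[\fc,\fc]$. The preimage of $[\fc,\fc]$ in $\fg$ splits as $\fs\oplus\R X$, and it contains all $\fh_u$.

To pass to the other points, let $\tilde\nabla$ be the connection of Killing transport on $T\Omega\oplus\mathfrak{so}(T\Omega)$. The first component of $\tilde\nabla_w(\xi,E)$ is $\nabla^h_w\xi-Ew$. Put $E=\nabla^hX$. Since $h(X,\cdot)=du/|V|^2$, this is a non-zero infinitesimal null rotation in the direction $V$. Consider the smooth sections
\[
(X,E),\qquad \nu=(0,E),\qquad \tilde\nabla_N\nu,\qquad \tilde\nabla_N\tilde\nabla_N\nu .
\]
The first component of the third section is $-EN\in X^\perp\setminus\R X$. That of the fourth has scalar product $2|EN|^2\ne0$ with $X$. So the four sections span a subbundle of rank 4 over $\Omega$. At generic points $\nu$ is the jet of an element of $\fh_u$, so this subbundle consists of the jets of $\fs\oplus\R X$. By density it is parallel and flat everywhere. Its parallel sections extend $\fs$ to $\Omega$, and the fourth section shows transversality to $\cF$.

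Choose a projective coordinate $u$, and let $A_i\in\fs$ have $\tau=u^i$. At generic points, and hence at all points, $Z_2=0$ and $\nabla\chi_2=-V$ on the plaque $u=0$. There $[A_0,A_2]=2A_1$ gives $Z_1=\frac12V$, and $[A_1,A_2]=A_2$ gives $\chi_2=-\frac12|V|^2$. \qed

\section{Lightlike conformal fields on non-conformally flat manifolds}

\begin{pr}\label{all}
$\Omega=M$.
\end{pr}

\pf Suppose not. Fix finitely many charts as in the proof of Proposition \ref{drift}. In each of them $\Omega$ is a disjoint union of sets $G\times P$ with open intervals $G$. We call those $G$ which meet the middle half of the chart {\em gaps}. For each $\delta>0$, all but finitely many gaps have length less than $\delta$; we call these {\em $\delta$-short}. For small $\delta$, the changes of charts are defined on whole $\delta$-short gaps. So if a path in a leaf meets only $\delta$-short gaps, its holonomy maps the first gap projectively onto the last.

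\medskip
{\bf Step 1.} {\em For each gap $G$, the function $|V|$ is bounded on $G\times P$, and the projective structure extends smoothly to $\bar G$.}

The elements of $\fs$ are conformal for $g_D$. By Killing transport they extend smoothly to $\bar G\times P$. The Wronskian of the functions $\tau$ of a basis of $\fs$ is a non-zero constant, so their 2-jets remain independent on $\bar G$. Both claims now follow from Proposition \ref{sl2}.

\medskip
{\bf Step 2.} {\em For small $\delta$, almost every orbit of $X$ in $\Omega$ meets a gap which is not $\delta$-short.}

Almost every $z=(u,x)\in\Omega$ has returns to points $(u_k,x_k)\to z$ in both time directions. In a projective coordinate their holonomy maps are
\begin{equation}\label{moeb}
F_k(u')=u_k+\frac{F_k'(u)\,(u'-u)}{1-c_k(u'-u)},\qquad F_k'(u)\to1,\qquad \frac{c_k}{t_k}\to\frac2{|V|^2}>0,
\end{equation}
by Proposition \ref{drift}. On $\R P^1$ these M\"obius maps converge pointwise to the constant $u$. If the orbit meets only $\delta$-short gaps, the $F_k$ preserve the gap $G\ni u$ and fix its endpoints. The endpoints must then develop to the same point of $\R P^1$ as $u$. This holds for only finitely many $u\in G$.

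\medskip
{\bf Step 3.} {\em The Schwarzian derivative $\mathcal S$ of the projective coordinates with respect to the coordinates $u$ of the fixed charts is bounded on $\Omega$.}

Replacing $u$ by $F(u)$ multiplies $g_D$ by $F'$. This changes the $(3,1)$-curvature tensor by a term proportional to the Schwarzian derivative of $F$. So the metrics $g_D$ of the projective charts define one invariant curvature tensor $R'$ on $\Omega$, and $X$ lies in its kernel. Let $N'$ be any lightlike vector with $h(X,N')=1$. For $e\in H$ orthogonal to $V$, apply (\ref{fix}) infinitesimally to $R'(N',e,N',V)$. This gives $R'(V,e,N',V)=0$. Hence
\[
k=h(R'(V,N')N',V)
\]
does not depend on $N'$, and it is a smooth invariant function. In a fixed chart the same transformation rule gives
\[
k=|V|^4\,(a\pm\tfrac12\mathcal S),\qquad a=\langle R^{g_D}(V,\partial_u)\partial_u,V\rangle/|V|^2,
\]
and $a$ is bounded. By Steps 1 and 2, $k$ is bounded almost everywhere, hence everywhere. Since $|V|$ is bounded below, $\mathcal S$ is bounded.

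\medskip
{\bf Step 4.} {\em The vector field $V$ is complete on $\Omega$.}

Along an integral curve with parameter $s$ we have $\frac{d}{ds}\log|V|_g=1+O(|V|_g)$. So $1/|V|_g$ is Lipschitz in $s$. The curve stays in a leaf, which lies in $\Omega$. If it cannot be continued beyond a finite parameter, it has infinite length, and therefore $|V|_g\to\infty$. By Step 1 it eventually meets only $\delta$-short gaps, for any given $\delta$.

By Step 3, for small $\delta$ each of these gaps has a projective coordinate whose derivative lies between $\frac12$ and $2$. In these coordinates the holonomy from a fixed parameter $s_0$ to $s$ is a M\"obius map $F$ of an interval $(0,l)$ onto an interval $(0,l')$. At the starting point $w$,
\[
F'(w)\le\frac{l\,l'}{4w(l-w)} .
\]
So $F'(w)$ is bounded independently of $s$. By (\ref{ret}) and $\nabla V=\mathrm{Id}$, the value $|V|^2(s)$ is comparable with $F'(w)\,e^{2(s-s_0)}|V|^2(s_0)$. It is therefore bounded, a contradiction.

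\medskip
{\bf Step 5.} Let $\tilde\Sigma$ be the universal covering of an orbit of $\fs$. It develops locally diffeomorphically into $\tilde G=\widetilde{SL_2}(\R)$, with $\fs$ generating the left translations. The leaves of $\cF$ in $\tilde\Sigma$ go into the left cosets of a connected Borel subgroup $B$. The field $X$, and $V$ modulo $X$, correspond to left invariant fields spanning its Lie algebra. Both are complete, so each leaf is mapped diffeomorphically onto a coset. Thus the right action of $B$ lifts to $\tilde\Sigma$, where it is free and proper. The quotient is a Hausdorff 1-manifold immersed in $\tilde G/B=\widetilde{\R P^1}$. Hence $\tilde\Sigma$ is mapped diffeomorphically onto the preimage of an open interval $I_\Sigma\subset\widetilde{\R P^1}$.

Since $\Omega\ne M$, some gap has an endpoint $u_+$ inside its chart, say the right one. By Step 1 there is $A\in\fs$ with $\tau(u_+)>0$. Choose $z=(u,x)$ near $u_+$ at which (\ref{moeb}) holds. The integral curve of $A$ through $z$ leaves $\Omega$ in finite time, at $u_+$. So $u_+$ is the right endpoint of $I_\Sigma$ for the orbit through $z$.

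Now take $t_k\to-\infty$ in (\ref{moeb}). Then $c_k\to-\infty$, and $F_k$ maps $[u,u_+]$ into an arbitrarily short interval at $u_k$. The point $\varphi_{t_k}z$ lies on the same orbit of $\fs$. The orbits through points near $z$ contain transversals to $\cF$ of uniform size. Hence $u_+\in I_\Sigma$, a contradiction. For a left endpoint use $t_k\to+\infty$. \qed

The first two results of the introduction are contained in the following statement.

\begin{pr}\label{main}
Let $X$ be a lightlike conformal field on a compact Lorentzian manifold $(M^n,g)$, $n\ge3$, whose flow is not relatively compact. Suppose that $(M^n,g)$ is not conformally flat or, more generally, that there is a tame invariant metric. Then $X$ is horocyclic, and $\pi_1(M)$ contains a non-abelian free group. Consequently, a compact Lorentzian manifold with an essential lightlike conformal field is conformally flat.
\end{pr}

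\pf By Propositions \ref{twist}, \ref{sl2} and \ref{all}, $X$ is horocyclic. The holonomy group of the transversal projective structure is a quotient of $\pi_1(M)$ in $PSL_2(\R)$, and it contains the maps (\ref{moeb}). An invariant probability measure on $\R P^1$ would be the Dirac mass at $u$ for almost every $u$. So this group is not amenable, and it contains a non-abelian free group by the Tits alternative. Finally, an essential field is not horocyclic, and its flow is not relatively compact. \qed

\section{Essential fields with a continuous invariant metric}

\begin{pr}
For each $n\ge3$ there is a compact conformally flat Lorentzian manifold $M^n$ with an essential lightlike conformal field whose flow preserves a continuous metric of the conformal class.
\end{pr}

\pf The conformal fields of $2\,du\,dv+dx^2$, $x\in\R^{n-2}$, which commute with $X=\partial_v$ are given by (\ref{kill}) with
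\[
\deg\tau\le2,\qquad Z=\tfrac12\tau'x+Ex+p+uq,\qquad \chi=-\tfrac14\tau''|x|^2-\langle q,x\rangle+\mathrm{const},
\]
where $E$ is skew. Those with $E=0$ form the Lie algebra of $\tilde G\ltimes\mathrm{Heis}$. The Heisenberg group has centre $\exp\R X$, and its quotient by the centre is $\R^2\otimes\R^{n-2}$, with $\R^2$ the standard representation. The chart is an open piece of a simply connected homogeneous space $Y$ of this group, which fibres over $\widetilde{\R P^1}$. The group $\tilde G$ acts freely and properly on $Y^+=\{x\neq0\}$, with quotient $S^{n-3}$. For $n=3$ we keep only one component of $Y^+$.

Let $\Gamma\subset SL_2(\R)$ be a torsion-free cocompact lattice, and let $\Pi\subset\tilde G$ be its preimage. Put $M=\Pi\backslash Y^+$. The Euler characteristic shows that $H^1(\Gamma,\R^2)\ne0$. Let $\xi$ be a non-trivial cocycle, with values in $\R^2\otimes e_1$. The obstruction to lifting $\xi$ to the Heisenberg group lies in $H^2(\Gamma,\R)$. It vanishes on $\Pi$, because the Euler class of the extension $\Pi\to\Gamma$ spans $H^2(\Gamma,\R)$. So there are homomorphisms
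\[
\varrho_s:\Pi\to\tilde G\ltimes\mathrm{Heis},\qquad \varrho_s(\gamma)=(s\,\xi(\gamma),s^2k(\gamma))\cdot\gamma .
\]
For $n=4$ we let them be trivial on $\pi_1(S^1)$. By the Ehresmann--Thurston principle (see \cite{Go88}), for small $s\ne0$ there is a structure on $M$ modelled on $Y$ with holonomy $\varrho_s$. Its developing map is close to the original one on a compact fundamental domain. This is a flat conformal structure, and $X$ descends to a lightlike conformal field.

To find the continuous metric, we construct a continuous section $x_0(u)$ over $\widetilde{\R P^1}$ whose graph is $\varrho_1(\Pi)$-invariant. It suffices to do this for $n=3$. A partition of unity gives a smooth map $(u,x,v)\mapsto(u,w(u,x,v))$ on $Y^+$ which is equivariant from $\varrho_0$ to $\varrho_1$. The fields $\partial_v$ and $x\partial_x+2v\partial_v$ commute with $\tilde G$. The derivatives of $w$ along them, divided by $x$, are $\Pi$-invariant, hence bounded. So as $x\to0$, the function $w$ converges locally uniformly to a function $x_0(u)$. This is the required section. For small $s$, the difference $x-sx_0(u)$ has no zeros on the developed fundamental domain. Therefore
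\[
|x-sx_0(u)|^{-2}\,(2\,du\,dv+dx^2)
\]
defines a continuous invariant metric on $M$.

The flow is not relatively compact. Otherwise $\varphi_{t_k}\to\mathrm{id}$ for some $t_k\to\infty$, and then $\varrho_s(\gamma_k)\exp(t_kX)\to1$ for suitable $\gamma_k\in\Pi$. Projecting to $\tilde G$ gives $\gamma_k=1$ for large $k$, which is absurd.

If $X$ were not essential, it would be horocyclic by Proposition \ref{main}. Then $\varrho_s(\Pi)$ would normalize a subalgebra $\fs\simeq\fsl$ of the algebra above. Such a subalgebra has $E=0$. By Malcev's theorem it is conjugate to the Lie algebra of $\tilde G$ by a unique element of $\R^2\otimes\R^{n-2}$. This element would be a fixed point of the affine action defined by $s\xi$, so $\xi$ would be a coboundary. Hence $X$ is essential. \qed

\begin{thebibliography}{DFMPZ25}
\bibitem[Bar01]{Bar} T. Barbot, Flag structures on Seifert manifolds, Geom. Topol. 5 (2001).
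\bibitem[Bau00]{Baum} H. Baum, Twistor spinors on Lorentzian symmetric spaces, J. Geom. Phys. 34 (2000).
\bibitem[BL04]{BL} H. Baum, F. Leitner, The twistor equation in Lorentzian spin geometry, Math. Z. 247 (2004).
\bibitem[DG91]{DG} G. D'Ambra, M. Gromov, Lectures on transformation groups: geometry and dynamics, Surveys in Differential Geometry 1 (1991).
\bibitem[Dip78]{Dip} P. Dippolito, Codimension one foliations of closed manifolds, Ann. of Math. 107 (1978).
\bibitem[DFMPZ25]{DFMPZ} S. Dumitrescu, C. Frances, K. Melnick, V. Pecastaing, A. Zeghib, A local Lorentzian Ferrand--Obata theorem for conformal vector fields, arXiv:2511.03713.
\bibitem[Fer71]{Fer} J. Lelong-Ferrand, Transformations conformes et quasi-conformes des vari\'et\'es riemanniennes compactes, Acad. Roy. Belg. Cl. Sci. M\'em. 39 (1971).
\bibitem[Fra05]{Fr05} C. Frances, Sur les vari\'et\'es lorentziennes dont le groupe conforme est essentiel, Math. Ann. 332 (2005).
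\bibitem[Fra15]{Fr15} C. Frances, About pseudo-Riemannian Lichnerowicz conjecture, Transform. Groups 20 (2015).
\bibitem[Fra16]{Fr18} C. Frances, Variations on Gromov's open-dense orbit theorem, arXiv:1605.05755.
\bibitem[FM21]{FM} C. Frances, K. Melnick, The Lorentzian Lichnerowicz conjecture for real-analytic, three-dimensional manifolds, arXiv:2108.07215.
\bibitem[Ghy87]{Ghys} \'E. Ghys, Flots d'Anosov dont les feuilletages stables sont diff\'erentiables, Ann. Sci. \'Ecole Norm. Sup. 20 (1987).
\bibitem[Gol85]{Go85} W. Goldman, Nonstandard Lorentz space forms, J. Differential Geom. 21 (1985).
\bibitem[Gol88]{Go88} W. Goldman, Geometric structures on manifolds and varieties of representations, Contemp. Math. 74 (1988).
\bibitem[KM98]{KM} D. Kleinbock, G. Margulis, Flows on homogeneous spaces and Diophantine approximation on manifolds, Ann. of Math. 148 (1998).
\bibitem[Kob72]{Kob} S. Kobayashi, Transformation Groups in Differential Geometry, Springer, 1972.
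\bibitem[LMZ26]{LMZ} T. Leistner, L. Mehidi, A. Zeghib, Locally conformally homogeneous Lorentzian spaces, arXiv:2602.02723.
\bibitem[MZ22]{MZ} L. Mehidi, A. Zeghib, On completeness and dynamics of compact Brinkmann spacetimes, arXiv:2205.07243.
\bibitem[MP19]{MP} K. Melnick, V. Pecastaing, The conformal group of a compact simply connected Lorentzian manifold, arXiv:1911.06251.
\bibitem[Oba71]{Oba} M. Obata, The conjectures on conformal transformations of Riemannian manifolds, J. Differential Geom. 6 (1971).
\bibitem[Pec14]{Pe16} V. Pecastaing, On two theorems about local automorphisms of geometric structures, arXiv:1402.5048.
\bibitem[Pec16]{Pe18} V. Pecastaing, Lorentzian manifolds with a conformal action of $SL(2,\R)$, arXiv:1609.00358.
\bibitem[Pec23]{Pe23} V. Pecastaing, Conformal actions of solvable Lie groups on closed Lorentzian manifolds, arXiv:2307.05436.
\bibitem[Zeg96]{Ze96} A. Zeghib, Killing fields in compact Lorentz 3-manifolds, J. Differential Geom. 43 (1996).
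\bibitem[Zeg97]{Ze99} A. Zeghib, Isometry groups and geodesic foliations of Lorentz manifolds. Part I, arXiv:dg-ga/9711015.
\end{thebibliography}
\end{document}
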